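\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\EE{\mathbb E}
\def\Hh{H_{\rm hom}}
\def\fh{f_{\rm hom}}
\def\cN{\mathcal N}
\def\cS{\mathcal S}
\def\cK{\mathcal K}
\def\cF{\mathcal F}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title{Strict convexity and correctors in the homogenization of viscous Hamilton--Jacobi equations in random media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider viscous Hamilton--Jacobi equations with a locally uniformly convex Hamiltonian in a random medium with finite range of dependence, such as a periodic medium with a positive density of independent defects. We prove that, above a critical level, the effective Hamiltonian is not affine on any convex set of codimension one. In the plane it is therefore strictly convex there, and we deduce that the cell problem has a unique sublinear solution with stationary gradient, which is the limit of the discounted approximations. For Hamiltonians of the form $\frac12|p|^2-V$ the critical level is the minimum of the effective Hamiltonian. No rotational symmetry, product structure or non-degeneracy of the law of the medium is required.

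{\bf MSC codes:} 35B27, 35F21, 35R60, 60K37

{\bf Keywords:} Stochastic homogenization, Hamilton--Jacobi equations, effective Hamiltonian, correctors
\end{abstract}

\section{Introduction}

We study the limit as $\e\to0$ of the viscous Hamilton--Jacobi equation
\begin{equation}\label{hj}
U_\e(x)-\frac\e2\triangle U_\e(x)+H\Big(\frac x\e,\nabla U_\e(x)\Big)=\psi(x),\qquad x\in\R^d,
\end{equation}
where $H$ is random and convex in the gradient. The example to keep in mind is
\begin{equation}\label{model}
H(y,p)=\frac12|p|^2-V(y),\qquad V(y)=V_{\rm per}(y)+\sum_{z\in\Z^d}X_zV_0(y-z),
\end{equation}
with $V_{\rm per}$ periodic, $V_0$ compactly supported, and $X_z$ bounded, independent and identically distributed. Braides, Dal Maso and Le Bris \cite{BDL} show by a variational method that a single non-negative defect does not alter the homogenized limit. Here the defects have positive density, as in the first-order problem of \cite{CLS}, and any sign.

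It is known \cite{KRV,LS05,AT14} that $U_\e$ converges almost surely to the solution of $U+\Hh(\nabla U)=\psi$, with $\Hh$ deterministic and convex. In a periodic medium much more is true. The cell problem
\begin{equation}\label{cell}
-\frac12\triangle\chi_p+H(x,p+\nabla\chi_p)=\Hh(p),\qquad x\in\R^d,
\end{equation}
has a periodic solution, unique up to constants. Moreover $\Hh$ is strictly convex, so that the homogenized Lagrangian $\fh=\Hh^*$ is differentiable. In a random medium, $\Hh$ is often constant near its minimum \cite{Sz}, and under ergodicity alone its level sets may contain segments at every level (see Section \ref{related}). The natural question is whether short-range dependence restores the periodic picture above the minimum.

We show that it does in the plane. For \eqref{model}, and for every bounded Lipschitz potential with finite range of dependence, $\Hh$ is strictly convex outside its minimum set, and at each point outside this set \eqref{cell} has exactly one sublinear solution with stationary gradient. The same holds for general locally uniformly convex Hamiltonians above a level defined in Section \ref{statement}. In dimension $d\ge3$ we exclude flat pieces of codimension one, but we do not obtain strict convexity.

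Correctors need not exist in stationary ergodic media, as Lions and Souganidis \cite{LS03} showed for first-order equations. Cardaliaguet and Souganidis \cite{CS} proved that \eqref{cell} has sublinear solutions when $p$ is an extreme point of a sublevel set of $\Hh$, which leaves open which points are extreme. Bakhtin and Dow \cite{BD} proved differentiability of effective Lagrangians for continuous models driven by Poisson processes, by applying linear maps that preserve the law of the process. A periodic background destroys this invariance. The closest results concern planar lattice models with independent, identically distributed weights. A preprint by OpenAI \cite{OAI} proves differentiability of the first-passage time constant for Gamma weights, and strict convexity of the limit shape for exponential weights. Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} extend differentiability to last-passage percolation with general non-degenerate weights. We do not use these works, although our proof may share geometric ideas with them. In our setting there are no optimal paths and no independent weights, and the medium may even be deterministic. We work with subsolutions throughout, and the viscosity replaces the non-degeneracy of the weights.

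\smallskip
The argument runs as follows. Suppose that a sublevel set of $\Hh$ has a facet, and consider tubes of width of order $w$ orthogonal to it. Let $t$ be the first length at which travelling inside such a tube costs, with high probability, $w$ more than the homogenized cost. Because of the viscosity, $t\le e^{Cw}$. Using independent parallel tubes and a conditional expectation, we construct in a tube of length $t$ subsolutions within $3w$ of affine functions whose slopes span the facet. These make it expensive to leave the tube sideways. Thus staying and leaving are both expensive, and a counting argument shows that the facet meets the interior of the sublevel set, which is absurd. For uniqueness, we show that two distinct correctors can be rearranged into subsolutions that produce a segment in a level set.

Several tools are borrowed. The regularized minimum of subsolutions is a form of the Hopf--Cole transform. Lemma \ref{upper} is an analogue of Kesten's upper tail estimate \cite{Ke}, and the counting argument is that of greedy lattice animals \cite{CGGK}. The identification of slopes at extreme points follows \cite{CS}, and the passage from uniqueness to convergence in probability follows \cite{GK}. Non-crossing arguments like that of Section \ref{correctors} are familiar from planar Busemann functions \cite{DH,JR}.

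\smallskip
Section \ref{statement} contains the assumptions and the results, and Section \ref{large} describes subsolutions at large scales. Section \ref{tubes} constructs almost affine subsolutions in tubes, which are used in Section \ref{facets} to exclude facets. The convexity theorem is completed in Section \ref{levels}. Correctors are treated in Section \ref{correctors}, and the model \eqref{model} in Section \ref{defects}. Section \ref{related} discusses the assumptions, and an appendix collects elementary properties of subsolutions.

\section{Statement of the results}\label{statement}

Let $d\ge2$. We fix $m>1$, $C_0\ge1$ and numbers $\lambda_R>0$ for $R>0$. We denote by $\Omega$ the set of functions $H\colon\R^d\times\R^d\to\R$ such that, for all $x,y,p$ and $R$,

\smallskip
(H1) $C_0^{-1}|p|^m-C_0\le H(x,p)\le C_0(1+|p|^m)$ and $|H(x,p)-H(y,p)|\le C_0(1+|p|^m)|x-y|$;

\smallskip
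(H2) $p\mapsto H(x,p)-\frac12\lambda_R|p|^2$ is convex on $\overline B_R$.

\smallskip\noindent
This set is compact for locally uniform convergence. For $A\subset\R^d$, let $\cF(A)$ be the $\sigma$-algebra generated by the values $H(x,p)$ with $x\in A$. We consider a probability $P$ on $\Omega$, with expectation $\EE$, such that

\smallskip
(H3) $P$ is invariant under translations of $x$ by $\Z^d$, and there is an integer $r_0\ge1$ such that $\cF(A)$ and $\cF(A')$ are independent whenever $\dist(A,A')\ge r_0$.

\smallskip\noindent
We write
$$
\cN u=-\frac12\triangle u+H(x,\nabla u).
$$

We use the following known facts. For $p\in\R^d$ and $\gamma\in(0,1]$, the equation
$$
\gamma\chi^\gamma_p+\cN(p\cdot x+\chi^\gamma_p)=0\qquad\hbox{in }\R^d
$$
has a unique bounded solution, which is stationary. The functions $\gamma\chi_p^\gamma$ and $\nabla\chi^\gamma_p$ are bounded, uniformly in $\gamma$ and $H$ and locally uniformly in $p$ \cite{AT15}. By elliptic regularity, $\nabla\chi_p^\gamma$ is bounded in $C^{1,1/2}$ with the same uniformity. There is a convex superlinear function $\Hh$ such that, almost surely,
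\begin{equation}\label{hom}
\lim_{\gamma\to0}\ \sup_{B_{R/\gamma}}|\gamma\chi^\gamma_p+\Hh(p)|=0\qquad\hbox{for all }p\in\R^d\hbox{ and }R>0;
\end{equation}
see \cite[Section 4]{AT14}. That paper considers $\R^d$-stationary ergodic laws, a case to which ours reduces by a uniform random translation in $[0,1)^d$.

We define $\mu_*$ as the infimum of the $\mu\in\R$ for which there is a constant $C$ such that, almost surely, some $u$ with $\|u\|_{W^{1,\infty}(\R^d)}\le C$ satisfies $\cN u\le\mu$ in the sense of distributions. The choice $u=0$ shows that $\mu_*\le\mathop{\rm ess\,sup}_H\sup_xH(x,0)$.

\begin{theorem}\label{main}
Assume {\rm(H1)--(H3)}. If $\Hh$ is affine on a convex set $F$ that meets $\{\Hh>\mu_*\}$, then $\dim F\le d-2$. In particular, if $d=2$, then $\Hh$ is not affine on any segment that meets $\{\Hh>\mu_*\}$.
\end{theorem}

\begin{definition}[corrector]
A corrector with slope $p$ is a measurable map $H\mapsto\chi_p\in C^2(\R^d)$, with $\chi_p(0)=0$, such that $\nabla\chi_p$ is $\Z^d$-stationary and bounded by a constant and, almost surely, \eqref{cell} holds and $\chi_p(x)=o(|x|)$ as $|x|\to\infty$.
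\end{definition}

\begin{theorem}\label{maincor}
Assume {\rm(H1)--(H3)} and $d=2$, and let $\Hh(p)>\mu_*$. Then there is a corrector $\chi_p$ with slope $p$, and it is unique up to events of probability zero. Moreover, $\chi^\gamma_p-\chi_p^\gamma(0)\to\chi_p$ in $C^2_{\rm loc}(\R^2)$, in probability, as $\gamma\to0$.
\end{theorem}

\begin{corollary}\label{quadratic}
Let $H(x,p)=\frac12|p|^2-V(x)$ satisfy {\rm(H3)}, with $\|V\|_{W^{1,\infty}}$ bounded by a constant. Then $\mu_*=\min\Hh$. If $d=2$, the conclusions of Theorem {\rm\ref{maincor}} hold for every $p$ outside the minimum set of $\Hh$, and $\Hh$ is not affine on any segment that leaves this set. Furthermore, $\fh$ is then differentiable at every $\xi$ such that $\fh$ is not affine on $[0,\xi]$.
\end{corollary}

\section{Subsolutions at large scales}\label{large}

For an open set $A$, we denote by $\cS_L^\mu(A)$ the set of locally Lipschitz functions $u$ with $|\nabla u|\le L$ and $\cN u\le\mu$ in the sense of distributions in $A$. When $A$ is convex they are extended to $\overline A$ by continuity. The properties of this class that we need are in Lemma \ref{app}.

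\begin{lemma}[blow-down]\label{blow}
Let $H$ satisfy \eqref{hom}, let $A$ be bounded, open and convex, and let $R_n\to\infty$. If $u_n\in\cS^\mu_L(R_nA)$ and $u_n(R_n\,\cdot)/R_n\to u$ uniformly, then $\Hh(\nabla u)\le\mu$ almost everywhere in $A$.
\end{lemma}

\begin{proof}
Suppose that $u$ is differentiable at $x_0$ and that $p=\nabla u(x_0)$ satisfies $\Hh(p)>\mu$. For $\eta>0$ small and $n$ large, \eqref{hom} shows that
$$
U_n(x)=p\cdot x+\chi_p^{1/R_n}(x)+\eta\sqrt{1+|x-R_nx_0|^2}
$$
satisfies $\cN U_n\ge\mu$ in $R_nA$. We apply Lemma \ref{app}(ii) in $R_nB_r(x_0)$, divide by $R_n$ and let $n\to\infty$. This gives
$$
\eta r\le\max_{|x-x_0|=r}\big(u(x)-u(x_0)-p\cdot(x-x_0)\big),
$$
which is false for $r$ small.
\end{proof}

\begin{lemma}[stationary subsolutions]\label{stat}
Let $|p+\nabla\chi_p^\gamma|\le L$ for all $\gamma$. There is a random function $\phi$, with $\phi(0)=0$ and stationary gradient, such that $p\cdot x+\phi\in\cS_L^{\Hh(p)}(\R^d)$ almost surely, $\EE\phi(z)=0$ for $z\in\Z^d$, and $\|\phi(x)\|_{L^2(P)}=o(|x|)$ as $|x|\to\infty$.
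\end{lemma}

\begin{proof}
This is classical. Along a sequence $\gamma\to0$, the fields $\nabla\chi_p^\gamma$ converge weakly in $L^2(\Omega\times(0,1)^d)$ to a stationary gradient $\nabla\phi$ with mean zero. By Mazur's lemma, convex combinations of tails of the sequence converge strongly. The differential inequality then follows from convexity and \eqref{hom}. Since (H3) implies ergodicity, the ergodic theorem gives $\phi(x)=o(|x|)$ almost surely, and hence in $L^2(P)$.
\end{proof}

Until the end of Section \ref{facets} we fix $\mu>\mu_*$, and we set
$$
\cK=\{\Hh\le\mu\},\qquad g(x)=\max_{p\in\cK}p\cdot x .
$$
We choose $\mu'<\mu$ such that almost surely there is $u_0$, bounded in $W^{1,\infty}$ by a constant, with $\cN u_0\le\mu'$. Lemma \ref{blow} gives $\Hh(0)\le\mu'$, so that $0$ is an interior point of $\cK$. We fix a constant $L$ that bounds $|\nabla u_0|+1$, and also $|p|$ and $|p+\nabla\chi_p^\gamma|$ whenever $\dist(p,\cK)\le1$. We write $\cS=\cS^\mu_L$ and $\cS^+=\cS^\mu_{L+1}$, and we let $\Lambda\ge1$ be a Lipschitz constant of $H(x,\cdot)$ on $\overline B_{L+1}$, valid for all $x$ and $H$.

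Let $c_0\in(0,1]$ satisfy $c_0(d/2+\Lambda)\le\mu-\mu'$. For $x\in\R^d$ we define the \emph{cone}
$$
v_x(y)=u_0(y)-u_0(x)-c_0\big(\sqrt{1+|y-x|^2}-1\big).
$$
For some constant $C_1$ we then have
\begin{equation}\label{cone}
v_x\in\cS(\R^d),\qquad v_x(x)=0,\qquad v_x(y)\le C_1-c_0|y-x|.
\end{equation}

\begin{lemma}[upper bound on increments]\label{upper}
Given $M,\e,a>0$, there is $c>0$ such that for $w$ large the following holds on an event $\mathcal G_w$ of probability at least $1-e^{-cw^2}$. For all $u\in\cS(\R^d)$,
$$
u(y)-u(x)\le g(y-x)+\e w\qquad\hbox{if }|x|\le e^{aw}\hbox{ and }|y-x|\le Mw.
$$
\end{lemma}

\begin{proof}
Let $\eta\in(0,1)$. We call a cube $Q=R(z+(0,1)^d)$, $z\in\Z^d$, regular if for every $u\in\cS(Q)$ the mean of $\nabla u$ on $Q$ is within $\eta$ of $\cK$. By Lemma \ref{blow}, the Ascoli--Arzel\`a theorem and the convexity of $\cK$, we can fix an integer $R\ge r_0$ such that a cube is irregular with probability at most $\eta/2$.

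Let $n=2\lfloor\eta w/(2R)\rfloor$, and consider cubical blocks made of $n^d$ cubes. According to the parities of the coordinates of $z$, a block splits into $2^d$ families of independent cubes. By Hoeffding's inequality, it contains more than $\eta n^d$ irregular cubes with probability at most $2^de^{-c'w^d}$. Let $\mathcal G_w$ be the event that this happens for no block meeting $B_{3e^{aw}}$. Since $d\ge2$, a union bound gives the required probability.

Let $\bar u(x)$ be the mean of $u$ on $x+(0,nR)^d$. This cube differs from a block by a fraction $O(1/n)$ of its volume. Hence, on $\mathcal G_w$ and for $w$ large, $\dist(\nabla\bar u,\cK)\le C\eta$ in $B_{2e^{aw}}$, with $C$ depending only on $d$ and $L$. Since also $|u-\bar u|\le C\eta w$, we obtain $u(y)-u(x)\le g(y-x)+C(M+2)\eta w$. It remains to choose $\eta$ small.
\end{proof}

\section{Almost affine subsolutions in tubes}\label{tubes}

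This section and the next prove the following statement.

\begin{proposition}\label{nofacet}
The boundary of $\cK$ contains no convex set of dimension $d-1$.
\end{proposition}

We argue by contradiction. Let $\nu$ be a unit vector such that the face
$$
F=\{p\in\cK:p\cdot\nu=\kappa\},\qquad\kappa=g(\nu)>0,
$$
has dimension $d-1$. We denote by $x^\perp$ the projection of $x$ onto $\nu^\perp$. As $F$ is the closed convex hull of its exposed points \cite[Theorem 18.7]{Ro}, we can choose affinely independent exposed points $p_1,\dots,p_d$ of $F$. The points
$$
p_i^*=\frac78p_i+\frac1{8d}\sum_{j=1}^dp_j
$$
lie in the relative interior of their convex hull. Therefore there is $\rho>0$ such that
\begin{equation}\label{corner}
\min_j\,(p_j-p_i^*)\cdot x\le-\rho|x^\perp|\qquad\hbox{for all $x$ and $i$.}
\end{equation}

\begin{lemma}[a direction of small cost]\label{free}
Given $i$, $M$ and $\e>0$, there is $\zeta\in\R^d$ such that $|\zeta^\perp|\ge M$ and $g(\zeta+x)-p_i\cdot(\zeta+x)\le\e$ for all $|x|\le M$.
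\end{lemma}

\begin{proof}
Let $y\in\nu^\perp$ be a unit vector such that $p_i$ is the only maximizer of $q\cdot y$ on $F$. For $\zeta=n\nu+n'y$, the quantity to be estimated is at most
$$
\max_{q\in\cK}\big(n(q-p_i)\cdot\nu+n'(q-p_i)\cdot y+M|q-p_i|\big).
$$
By compactness, as $n\to\infty$ this tends to $\max_{q\in F}(n'(q-p_i)\cdot y+M|q-p_i|)$, which in turn tends to $0$ as $n'\to\infty$.
\end{proof}

We fix integers $K$ and $K'$ such that
\begin{equation}\label{K}
\rho K\ge9,\qquad c_0K\ge2,\qquad K'\ge K,\qquad\kappa K'\ge LK+6,
\end{equation}
and we set $a_0=12\Lambda K$. Let $\alpha\in(0,1)$ be a parameter, to be chosen at the end of Section \ref{facets}. Let $w$ be a large integer and $\ell=K'w$. We consider the tubes
$$
T(a,b;r)=\{x:a<x\cdot\nu<b,\ |x^\perp|<r\},\qquad T(a,b)=T(a,b;Kw).
$$
For a bounded convex open set $A$ and an integer $s\ge0$ we define
\begin{align*}
G_i(A)&=\min\Big\{\osc_A\phi:\ p_i\cdot x+\phi\in\cS(A)\Big\},\\
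W_i(s)&=\max\Big\{\phi(s\nu)-\max_{y\in\nu^\perp,\ |y|\le Kw}\phi(y):\ p_i\cdot x+\phi\in\cS^+(T(0,s+\ell))\Big\}.
\end{align*}
The classes are not empty, since they contain $u_0$. By Lemma \ref{app}(i), the extrema are attained and are semicontinuous functions of the restriction of $H$ to $A$ and to $T(0,s+\ell)$, respectively. Note that $G_i(A)$ increases with $A$. One may think of $W_i(s)$ as the excess cost of a journey of length $s$ inside a tube.

We call an integer $s$ \emph{cheap} if $P(W_i(s)\le w)\ge\alpha$ for every $i$. Since $W_i(0)\le0$, the length $0$ is cheap. We define $t=t(w)$ as the least integer in $[10\ell,\lceil e^{a_0w}\rceil]$ that is not cheap, and we set $t=\lceil e^{a_0w}\rceil$ if there is none. Then
\begin{equation}\label{near}
\hbox{every point of $[-3\ell,t+3\ell]$ is within $13\ell$ of a cheap length.}
\end{equation}

\begin{proposition}\label{affine}
For every $\alpha$ and $i$ we have $P\big(G_i(T(0,t+2\ell))>3w\big)\to0$ as $w\to\infty$.
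\end{proposition}

\begin{proof}
Fix $M\ge K$ and let $A=T(-\ell,t+3\ell;Mw)$. We claim that
\begin{equation}\label{mean}
\limsup_{w\to\infty}\frac1w\,\EE G_i(A)\le2.
\end{equation}
This implies the statement. Indeed, given $n$, for $M$ and $w$ large the set $A$ contains $n$ translates of $T(0,t+2\ell)$ by vectors of $\Z^d$, at mutual distance at least $r_0$. If $\pi$ is the probability in the statement, monotonicity and independence give $\EE G_i(A)\ge3w(1-(1-\pi)^n)$. Hence $\limsup\pi\le1-3^{-1/n}$ for every $n$.

To prove \eqref{mean}, let $\e>0$, and let $\phi$ be given by Lemma \ref{stat} for $p=p_i$. Set $M'=M+K+13K'+2$, let $\zeta$ be given by Lemma \ref{free} for $M'$ and $\e$, and let $z\in\Z^d$ be nearest to $w\zeta$. We apply Lemma \ref{upper} with the constants $|\zeta|+M'$, $\e$ and $2a_0$. On $\mathcal G_w$ we have
\begin{equation}\label{hop}
\phi(y')\le\phi(y)+2\e w\qquad\hbox{if }|y|\le e^{2a_0w}\hbox{ and }|y'-y-z|\le(M'-1)w.
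\end{equation}

Fix $x\in A$, and let $s$ be a cheap length within $13\ell$ of $x\cdot\nu$. Let $N$ be the first $k\ge1$ such that the variable $W_i(s)$, computed in the tube translated by $-kz$, is at most $w$. Since $|z^\perp|\ge M'w-\sqrt d$, these tubes are at distance at least $r_0$ from each other and from $A$. Therefore
\begin{equation}\label{geo}
P(N>k\,|\,\cF(A))\le(1-\alpha)^k\qquad\hbox{for all }k\ge0.
\end{equation}
By the definition of $W_i$, there is $y\in\nu^\perp$ with $|y|\le Kw$ such that $\phi(s\nu-Nz)\le\phi(y-Nz)+w$. Consider the successive points
$$
-(N+1)z,\quad y-Nz,\quad s\nu-Nz,\quad s\nu-(N-1)z,\quad\dots,\quad s\nu-z,\quad x.
$$
If $N\le w^2$, then \eqref{hop} applies on $\mathcal G_w$ to every consecutive pair except the second. In all cases $|\phi(x)|\le Ce^{a_0w}$. We obtain
\begin{equation}\label{chain1}
\phi(x)\le w+2\e w(N+1)+|\phi(-(N+1)z)|+Ce^{a_0w}{\bf1}_{\mathcal G_w^c\cup\{N>w^2\}}.
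\end{equation}

Next let $x_*$ and $b$ be points of $\Z^d$ nearest to $(x\cdot\nu)\nu$ and to $t\nu$, and let $s'$ be a cheap length within $13\ell$ of $t-x\cdot\nu$. Let $N'$ be the first $k\ge1$ such that $W_i(s')$, computed in the tube translated by $x_*+kz$, is at most $w$. It also satisfies \eqref{geo}. For a suitable $y\in\nu^\perp$ with $|y|\le Kw$, we argue in the same way along the points
$$
x,\quad x_*+z,\quad\dots,\quad x_*+(N'-1)z,\quad x_*+N'z+y,\quad x_*+N'z+s'\nu,\quad b+(N'+1)z,
$$
where $x$ is followed directly by $x_*+z+y$ if $N'=1$. This gives
\begin{equation}\label{chain2}
\phi(b)-\phi(x)\le w+2\e w(N'+1)+|\phi(b+(N'+1)z)-\phi(b)|+Ce^{a_0w}{\bf1}_{\mathcal G_w^c\cup\{N'>w^2\}}.
\end{equation}

We now set $\bar\phi(x)=\EE(\phi(x)\,|\,\cF(A))$, using a regular conditional probability. The restriction of $H$ to $A$ is fixed by the conditioning, so Jensen's inequality gives $p_i\cdot x+\bar\phi\in\cS(A)$. From \eqref{geo}, \eqref{chain1} and the conditional Cauchy--Schwarz inequality we get
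$$
\bar\phi(x)\le w+2\e w(1+1/\alpha)+\mathcal E,
$$
where
$$
\mathcal E=\sum_{k\ge1}(1-\alpha)^{\frac{k-1}2}\,\EE\big(\phi(-(k+1)z)^2\,\big|\,\cF(A)\big)^{1/2}+Ce^{a_0w}\big(P(\mathcal G_w^c\,|\,\cF(A))+(1-\alpha)^{w^2}\big).
$$
The variable $\mathcal E$ does not depend on $x$. By continuity, the bound holds almost surely for all $x\in A$ at once. The norm $\|\phi(-(k+1)z)\|_{L^2(P)}$ is at most $Ckw$, and it is $o(w)$ for each $k$. Together with Lemma \ref{upper}, this gives $\EE\mathcal E=o(w)$. Likewise, \eqref{chain2} and stationarity give
$$
\bar\phi(b)-\bar\phi(x)\le w+2\e w(1+1/\alpha)+\mathcal E'\quad\hbox{for all }x\in A,\qquad\EE\mathcal E'=o(w).
$$
Adding the two bounds, we find
$$
G_i(A)\le\osc_A\bar\phi\le2w+4\e w(1+1/\alpha)+\mathcal E+\mathcal E'-\bar\phi(b).
$$
Since $\EE\bar\phi(b)=0$ and $\e$ is arbitrary, \eqref{mean} follows.
\end{proof}

\begin{corollary}[effect of the viscosity]\label{costly}
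For $w$ large, the length $t$ is not cheap.
\end{corollary}

\begin{proof}
We only have to consider the case $t=\lceil e^{a_0w}\rceil$. With probability tending to $1$, there is $u\in\cS(T(0,t+2\ell))$ such that $u-p_1\cdot x$ has oscillation at most $3w$. Take a unit vector $f\in\nu^\perp$, and set
$$
E(x)=e^{4\Lambda(f\cdot x-Kw)},\qquad\sigma=\tfrac12e^{-8\Lambda Kw},\qquad\tilde u=u+\frac E{8\Lambda}+\sigma\,\nu\cdot x .
$$
In the tube we have $|\nabla(\tilde u-u)|\le E\le1$ and $\triangle(\tilde u-u)=2\Lambda E$. Hence $\tilde u\in\cS^+(T(0,t+2\ell))$, and $W_1(t)\ge\sigma t-3w-1$. Since $\sigma t\ge\frac12e^{4\Lambda Kw}$, we conclude that $P(W_1(t)\le w)<\alpha$ for $w$ large.
\end{proof}

\section{Exclusion of facets}\label{facets}

By Corollary \ref{costly}, for $w$ large we can fix $i$ such that $P(W_i(t)\le w)<\alpha$. We write $p^*=p_i^*$.

We first record the places in the tube $T(0,t+2\ell)$ where the subsolutions we need are not available. An interval $(a,b)\subset(0,t+2\ell)$ is called \emph{rough} if $G_j(T(a,b))>3w$ for some $j$. Let $m_0=-r_0$. Recursively, let $m_{n+1}$ be the least integer $m\in(m_n+r_0,t+2\ell]$ such that $(m_n+r_0,m)$ is rough, as long as one exists. The \emph{marks} of the tube are $m_1,m_2,\dots$, together with $t$ if $W_i(t)\le w$. Their number $N$ depends only on the restriction of $H$ to the tube.

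\begin{lemma}\label{marks}
{\rm(i)} An interval $(a,b)\subset(0,t+2\ell)$ is not rough if $[a-r_0,b+1]$ contains no mark.

{\rm(ii)} If $\beta>0$ and $\alpha=e^{-2\beta}$, then $\EE e^{\beta N}\le2$ for $w$ large.
\end{lemma}

\begin{proof}
In case (i), $(a,b)$ is contained either in some $(m_n+r_0,m_{n+1}-1)$, or in $(m_n+r_0,t+2\ell)$ with $m_n$ the last term of the sequence. Neither interval is rough.

To prove (ii), let $\pi$ be the probability that $(0,t+2\ell)$ is rough, which tends to $0$ by Proposition \ref{affine}. The event $\{m_n=m\}$ belongs to $\cF(T(0,m))$. If it occurs and $m_{n+1}$ exists, then $(m+r_0,t+2\ell)$ is rough, and this is an independent event of probability at most $\pi$. So $m_n$ exists with probability at most $\pi^n$. By the Cauchy--Schwarz inequality,
$$
(\EE e^{\beta N})^2\le(1+\alpha e^{2\beta})\sum_{n\ge0}(\pi e^{2\beta})^n\le4
$$
for $w$ large.
\end{proof}

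We now cover the space with tubes. Let $\delta=1/(20L\sqrt d)$, and let $\mathcal Z$ be the lattice generated by an orthonormal basis of $\nu^\perp$. For $(n,k)\in\Z\times\mathcal Z$, let $o_{n,k}\in\Z^d$ be nearest to $nt\nu+\delta wk$. The \emph{cell} with index $(n,k)$ is $o_{n,k}+T(0,t+2\ell)$. Its marks are defined by translation, and their number $N_{n,k}$ has the law of $N$. A \emph{chain} of length $J$ is a sequence of $J$ indices, starting at $(0,0)$, in which consecutive terms satisfy $|n-n'|\le1$ and $|k-k'|\le2K/\delta$. For a chain $\Gamma$, we denote by $N(\Gamma)$ the sum of the $N_{n,k}$ over its \emph{distinct} indices.

\begin{lemma}[descent of a supersolution]\label{descent}
There is a constant $C_2$, independent of $\alpha$ and $w$, such that for $w$ large the following holds almost surely. Let $J\ge1$, and let $U\in C^2(\R^d)$ satisfy $|\nabla U|\le L$ in $\R^d$ and $\cN U\ge\mu$ in $B_{4tJ}$. Set $\Psi=U-p^*\cdot x$. Then there are a chain $\Gamma$ of length $J$ and points $x_0,x_J\in B_{4tJ}$, with $|x_J-x_0|\le2tJ$, such that
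$$
\Psi(x_J)-\Psi(x_0)\le-\frac w4J+C_2wN(\Gamma).
$$
\end{lemma}

\begin{proof}
A \emph{station} consists of a cell and a point $o_{n,k}+\sigma\nu$ on its axis, with height $\sigma\in[\ell,t+\ell]$. Every point of $\R^d$ is within $\sqrt d(\delta w+1)$ of a station. A point on the bottom face of a cell is within the same distance of a station of height $t$. We start from the station $x_0=t\nu$ of the cell $(0,0)$, and we describe the passage from a station $x=o+\sigma\nu$ to the next one, $x^+$.

\smallskip
{\it Step 1: the domain and the subsolutions.} We choose a domain $A=o+T(a,\sigma+\ell)$, and a list of at most $d+2$ elements of $\cS^+(A)$ vanishing at $x$. The list always contains the cone $v_x$.

If the cell has a mark in $[\sigma-2\ell,\sigma+2\ell]$, we take $a=\sigma-\ell$ and add nothing to the list. We call this a \emph{short} step.

Otherwise we take $a=m+r_0+1$, where $m$ is the highest mark below $\sigma$, or $a=0$ if there is none. Then $a\le\sigma-\ell$. By Lemma \ref{marks}(i), there are $u_1,\dots,u_d\in\cS(A)$, vanishing at $x$, such that
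\begin{equation}\label{uj}
u_j(y)\le p_j\cdot(y-x)+3w\qquad\hbox{for }y\in\overline A,
\end{equation}
and we add them to the list. Suppose moreover that $\sigma=t$ and $a=0$. Since $t$ is not a mark, there is $u_W\in\cS^+(A)$, vanishing at $x$, such that $u_W(y)\le p_i\cdot(y-x)-w$ on the bottom face of $A$. We then add $u_*=\frac78u_W+\frac1{8d}\sum_ju_j$ to the list. It satisfies
\begin{equation}\label{ustar}
u_*(y)\le p^*\cdot(y-x)-\frac w2\qquad\hbox{on the bottom face of }A.
\end{equation}

{\it Step 2: the next station.} By Lemma \ref{app}(iii), there is an element of $\cS^+(A)$ that lies below all the functions of the list and is at least $-\lambda_{L+1}^{-1}\log(d+2)$ at $x$. Comparing it with $U$ by Lemma \ref{app}(ii), we find $x'\in\partial A$ such that
$$
U(x')-U(x)\le v(x')+\lambda_{L+1}^{-1}\log(d+2)\qquad\hbox{for every $v$ in the list.}
$$
Let $x^+$ be a station within $\sqrt d(\delta w+1)$ of $x'$, chosen of height $t$ if $x'$ lies on the bottom face of the cell. By the choice of $\delta$, for $w$ large and every $v$ in the list we have
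\begin{equation}\label{inc}
U(x^+)-U(x)\le v(x')+\frac w8,\qquad\Psi(x^+)-\Psi(x)\le v(x')-p^*\cdot(x'-x)+\frac w8 .
\end{equation}
The set $\overline A$ and the point $x^+$ are within $t+3\ell\le2t$ of $x$. We can therefore perform $J$ steps inside $B_{4tJ}$, and the indices of the cells used form a chain $\Gamma$. Since $|x'-x|\ge Kw$, we get from \eqref{cone}, \eqref{K} and \eqref{inc} that
\begin{equation}\label{mono}
U(x^+)\le U(x)-w.
\end{equation}

{\it Step 3: the increments of $\Psi$.} We sort the steps into four classes and estimate $I=\Psi(x^+)-\Psi(x)$ by \eqref{inc}. Note that \eqref{corner} and \eqref{uj} give
\begin{equation}\label{I}
I\le-\rho|(x'-x)^\perp|+3w+\frac w8
\end{equation}
for every step that is not short.

(a) \emph{Obstructed steps} are the short steps, and the other steps for which $a>0$ and $x'$ is on the bottom face of $A$. For a short step we use $v_x$ and $|x'-x|\le2\ell$, and for the others we use \eqref{I}. In both cases $I\le C_3w$, with $C_3=2LK'+1$.

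(b) \emph{Exits} are the steps, not short, for which $x'$ is not on the bottom face of $A$. If $x'$ is on the lateral face, \eqref{I} and \eqref{K} give $I\le-5w$. If it is on the top face, then $p^*\cdot(x'-x)\ge\kappa\ell-LKw\ge6w$, and the cone gives $I\le-5w$ again.

In the remaining steps $a=0$ and $x'$ is on the bottom face of the cell.

(c) \emph{Full crossings} are those with $\sigma=t$. By \eqref{ustar}, $I\le-w/4$.

(d) \emph{Partial crossings} are those with $\sigma\ne t$. By \eqref{I}, $I\le4w$.

Let $J_a,J_b,J_c,J_d$ be the numbers of steps in these classes. The first station has height $t$, and so does every station that follows a crossing. Hence $J_d\le J_a+J_b$, and
$$
\Psi(x_J)-\Psi(x_0)+\frac w4J\le w\Big(\big(C_3+\tfrac14\big)J_a-\tfrac{19}4J_b+\tfrac{17}4J_d\Big)\le(C_3+5)wJ_a .
$$

{\it Step 4: the number of obstructed steps.} In an obstructed step, $x$ or $x^+$ is within $3\ell$ of a point $o+m\nu$, where $m$ is a mark of the cell of $x$. The oscillation of $U$ on a ball of radius $3\ell$ is at most $6LK'w$. By \eqref{mono}, such a ball contains at most $6LK'+1$ of the stations $x_0,\dots,x_J$. Therefore $J_a\le2(6LK'+1)N(\Gamma)$, which concludes the proof.
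\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{nofacet}}]
There are at most $\Delta^J$ chains of length $J$, with $\Delta$ independent of $\alpha$ and $w$. Reducing $n$ modulo $2$ and the coordinates of $k$ modulo $\lceil3K/\delta\rceil$, we divide the cells into $n_0$ classes, with $n_0$ independent of $\alpha$ and $w$. For $w$ large, the cells of each class are at mutual distance at least $r_0$.

We choose $\beta$ such that $2\Delta e^{-\beta/(8C_2n_0)}<1$, then $\alpha=e^{-2\beta}$, and finally $w$ so large that all the preceding statements hold. By H\"older's inequality and Lemma \ref{marks}(ii), every chain of length $J$ satisfies $\EE e^{\beta N(\Gamma)/n_0}\le2^J$. By Markov's inequality and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{animal}
N(\Gamma)\le\frac J{8C_2}\qquad\hbox{for all large $J$ and all chains of length $J$.}
\end{equation}

Let $q=p^*+\frac w{20t}\nu$. Since $q\cdot\nu>\kappa$, we have $\Hh(q)>\mu$, and $\dist(q,\cK)\le1$. We take $U=q\cdot x+\chi_q^{1/J}$. By \eqref{hom}, almost surely $\cN U\ge\mu$ in $B_{4tJ}$ for $J$ large, and the oscillation of $\chi_q^{1/J}$ on this ball is $o(J)$. Lemma \ref{descent} and \eqref{animal} then give
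$$
-\frac w{10}J-o(J)\le\Psi(x_J)-\Psi(x_0)\le-\frac w8J .
$$
This is a contradiction as $J\to\infty$.
\end{proof}

\section{Segments joining different levels}\label{levels}

It remains to exclude segments that are not contained in a level set. This does not require independence.

\begin{lemma}\label{radial}
If $\Hh$ is affine on a segment $[q_0,q_1]$, then it is constant on it.
\end{lemma}

\begin{proof}
Let $\mu_j=\Hh(q_j)$, and suppose that $\mu_0<\mu_1$. Set $\bar q=(q_0+q_1)/2$ and $\bar\mu=(\mu_0+\mu_1)/2$. We fix $H$ satisfying \eqref{hom}, and we set $U_j=q_j\cdot x+\chi^\gamma_{q_j}$ and $Z=U_1-U_0$. Let $L$ bound $|\nabla U_j|$, and let $\Lambda$ be a Lipschitz constant of $H(x,\cdot)$ on $\overline B_{L+1}$. The positive constants below do not depend on $\gamma$.

In $B_{2/\gamma}$ we have $\cN U_j=\mu_j+o(1)$ as $\gamma\to0$, so that
$$
-\tfrac12\triangle Z\ge\mu_1-\mu_0-o(1)-\Lambda|\nabla Z|.
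$$
Integrating against a fixed non-negative test function, we see that $\sup|\nabla Z|$ is bounded below on every unit ball contained in $B_{2/\gamma}$. As $\nabla Z$ is uniformly Lipschitz, there are $c,r\in(0,1)$ and, for every $z\in\Z^d\cap B_{3/(2\gamma)}$, a point $y_z\in B_1(z)$, such that $|\nabla Z|\ge c$ on $B_r(y_z)$. By (H2), $\bar U=(U_0+U_1)/2$ satisfies
$$
\cN\bar U\le\bar\mu+o(1)-\tfrac18\lambda_L|\nabla Z|^2 .
$$

Let $R=2\sqrt d+2$ and $\theta(x)=(R^2-|x|^2)_+^n$, with $n\ge3$. For $|x|<R$,
$$
-\tfrac12\triangle\theta+\Lambda|\nabla\theta|=n(R^2-|x|^2)^{n-2}\big(-2(n-1)|x|^2+(d+2\Lambda|x|)(R^2-|x|^2)\big).
$$
We fix $n$ so large that this is negative for $r\le|x|<R$. The function $\Theta=\sum_z\theta(\cdot-y_z)$ is bounded in $C^2$. Every point of $B_{1/\gamma}$ is within $R/2$ of some $y_z$. Hence $-\frac12\triangle\Theta+\Lambda|\nabla\Theta|\le-c'$ at the points of $B_{1/\gamma}$ that are outside all the balls $B_r(y_z)$. For a small fixed $\e>0$ and all small $\gamma$, it follows that $\cN(\bar U+\e\Theta)\le\bar\mu-c''$ in $B_{1/\gamma}$. Lemma \ref{blow} gives $\Hh(\bar q)\le\bar\mu-c''$, a contradiction.
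\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main}}]
By Lemma \ref{radial}, $\Hh$ is equal to a constant $\mu>\mu_*$ on $F$. Since $\Hh(0)<\mu$, the set $F$ lies in the boundary of $\{\Hh\le\mu\}$. Proposition \ref{nofacet} gives $\dim F\le d-2$.
\end{proof}

\section{Construction of correctors}\label{correctors}

In this section $d=2$, $\mu>\mu_*$ and $\cK=\{\Hh\le\mu\}$. We begin with uniqueness, in a form that allows additional randomness.

\begin{proposition}\label{unique}
Let $p$ be an extreme point of $\cK$. Let $(H,u,u')$ be a random triple such that $H$ has law $P$, and $u,u'\in C^2(\R^2)$ solve $\cN u=\cN u'=\mu$ with gradients bounded by a constant. Suppose that the law of $(H,\nabla u,\nabla u')$ is invariant under $\Z^2$, and that almost surely $u-p\cdot x$ and $u'-p\cdot x$ are $o(|x|)$. Then $Z=u-u'$ is almost surely constant.
\end{proposition}

\begin{proof}
After an independent uniform translation in $[0,1)^2$, we may assume invariance under $\R^2$. Properties \eqref{hom} and \eqref{cone} are not affected. We increase $L$ so that it bounds $|\nabla u|$ and $|\nabla u'|$, and we write $\lambda=\lambda_L$.

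Suppose that $Z$ is non-constant with positive probability. We can choose $p'\ne0$ with $|p'-p|\le c_0/4$, and a unit vector $\tau\perp p'$, such that $\tau\cdot\nabla Z$ does not vanish identically with positive probability. Indeed, the admissible $\tau$ include two independent directions. We call a point $x$ \emph{$b$-good} if
$$
|u(y)-u(x)-p\cdot(y-x)|\le b+\frac{c_0}4|y-x|\qquad\hbox{for all }y,
$$
and the same holds for $u'$. Almost surely, every point is $b$-good for some $b$. By stationarity, we can fix $h\in\R$, $\eta\in(0,1)$ and $b$ such that the event
$$
E=\{0\hbox{ and }h\tau\hbox{ are $b$-good, and }Z(h\tau)\ge Z(0)+5\eta\}
$$
has positive probability.

\smallskip
{\it Step 1: corridors.} We claim that there is a constant $r$ with the following property. Every $b$-good point $x\in\R\tau$ belongs to an unbounded connected open set $O$ such that
\begin{equation}\label{corridor}
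Z>Z(x)-\eta\ \hbox{ in }O,\qquad O\cap\{y:p'\cdot y\ge0\}\subset B_r(x).
\end{equation}
Choose $a$ such that $\lambda^{-1}\log(1+e^{-\lambda a})<\eta$, and set
$$
v=-\frac1\lambda\log\big(e^{-\lambda(u-u(x))}+e^{-\lambda(a+v_x)}\big).
$$
Then $v\in\cS^\mu_L(\R^2)$ by Lemma \ref{app}(iii), and $v(x)>-\eta$. Let $O$ be the component of the open set $\{v-u'+u'(x)>-\eta\}$ that contains $x$. By Lemma \ref{app}(ii), it is unbounded. The first property in \eqref{corridor} follows from $v\le u-u(x)$. From $v\le a+v_x$ we get $u'(y)-u'(x)\le a+C_1+1-c_0|y-x|$ in $O$. Since $x$ is $b$-good and $p'\cdot x=0$, this yields
$$
p'\cdot y\le a+b+C_1+1-\frac{c_0}2|y-x|\qquad\hbox{in }O,
$$
and the claim follows. Exchanging $u$ and $u'$, we obtain a similar set in which $Z<Z(x)+\eta$.

\smallskip
{\it Step 2: oscillations on a line.} We order the line $\R\tau$ in the direction of $\tau$. A \emph{peak} is a triple $y_1<y_2<y_3$ of $b$-good points of this line, with gaps larger than $2r$, such that $Z(y_2)\ge\max(Z(y_1),Z(y_3))+4\eta$.

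Let $S=2r+|h|+1$. By Birkhoff's theorem, with positive probability the integers $n\ge0$ for which the translate of $E$ to $nS\tau$ occurs have positive density. Since $Z(nS\tau)=o(n)$, three of them, $n_1<n_2<n_3$, give values of $Z(nS\tau)$ within $\eta$ of each other. Then $(n_1S\tau,(n_2S+h)\tau,n_3S\tau)$ is a peak. By countability, some fixed triple is a peak with positive probability.

We apply Birkhoff's theorem again, to sufficiently spaced translates of this triple. With positive probability there is $c>0$ such that, for all large $R$, the segment $[0,R]\tau$ contains at least $cR$ peaks, lying in intervals at mutual distance larger than $2r$. We fix such a realization. We keep the middle point of each peak. Between two consecutive middle points we keep, of the two outer points lying there, one where $Z$ is smallest. We obtain $b$-good points $x_1<\dots<x_N$ in $[0,R]\tau$, with $N\ge cR$ and gaps larger than $2r$, such that
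$$
(-1)^k\big(Z(x_{k+1})-Z(x_k)\big)\ge4\eta\qquad\hbox{for }1\le k<N.
$$

{\it Step 3: rearrangement.} Let $A=\{y:|y|<2,\ p'\cdot y<0\}$. In the set given by Step 1, take a simple polygonal arc from $x_k$ to its first point on $\partial B_{2R}$, and keep the part after its last visit to $\{p'\cdot y\ge0\}$. For $R$ large, this is a cross-cut $\Gamma_k$ of the half-disc $RA$, joining a point $z_k\in\R\tau\cap B_r(x_k)$ to the circular boundary. We choose it so that $Z>Z(x_k)-\eta$ on $\Gamma_k$ for $k$ odd, and $Z<Z(x_k)+\eta$ on $\Gamma_k$ for $k$ even. With $\sigma_k=\frac12(Z(x_k)+Z(x_{k+1}))$, we have
\begin{equation}\label{sep}
(-1)^k(Z-\sigma_k)<-\eta\ \hbox{ on }\Gamma_k,\qquad(-1)^k(Z-\sigma_k)>\eta\ \hbox{ on }\Gamma_{k+1}.
\end{equation}
In particular, consecutive arcs are disjoint. Since $z_1<\dots<z_N$, each $\Gamma_k$ separates $\Gamma_{k-1}$ from $\Gamma_{k+1}$, by the Jordan curve theorem. So the arcs are pairwise disjoint, and they cut $RA$ into consecutive regions $A_0,\dots,A_N$, with $A_k$ between $\Gamma_k$ and $\Gamma_{k+1}$.

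Let $\Phi$ be a smooth non-decreasing function, equal to $0$ on $(-\infty,-\eta]$ and to $\e>0$ on $[\eta,\infty)$. Taking $\e$ small, independently of $R$, we can ensure $|\Phi'|\le1/4$ and $|\Phi''|\le3\lambda/16$. We define $Y_R=0$ in $A_0$, $Y_R=(N-1)\e$ in $A_N$, and
$$
Y_R=(k-1)\e+\Phi\big((-1)^k(Z-\sigma_k)\big)\qquad\hbox{in }A_k,\quad1\le k<N.
$$
By \eqref{sep}, $Y_R$ extends to a $C^2$ function that is constant near each arc. By Lemma \ref{app}(iv), both functions $\frac12(u+u')\pm Y_R$ belong to $\cS^\mu_L(RA)$.

Along a sequence $R\to\infty$, the equi-Lipschitz functions $Y_R(R\,\cdot)/R$ converge uniformly on $\overline A$ to some $Y$. Lemma \ref{blow} gives $p\pm\nabla Y\in\cK$ almost everywhere. Since $p$ is extreme, $Y$ is constant. This contradicts $Y_R(z_N)-Y_R(z_1)=(N-1)\e\ge(cR-1)\e$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{maincor}}]
Let $\mu=\Hh(p)$. By Theorem \ref{main}, $p$ is an extreme point of $\cK$. Uniqueness therefore follows from Proposition \ref{unique}.

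The functions $u^\gamma=p\cdot x+\chi^\gamma_p-\chi_p^\gamma(0)$ lie in a fixed compact subset of $C^2_{\rm loc}(\R^2)$. Given two sequences $\gamma_n,\gamma_n'\to0$, let $(H,u,u')$ be a limit in law of $(H,u^{\gamma_n},u^{\gamma'_n})$ along a subsequence. The law of $(H,\nabla u,\nabla u')$ is invariant under $\Z^2$, and \eqref{hom} gives $\cN u=\cN u'=\mu$.

By the ergodic theorem, almost surely $u(Rx)/R\to\xi\cdot x$ locally uniformly, where the random vector $\xi$ satisfies $\EE\xi=\EE\int_{(0,1)^2}\nabla u=p$. By Lemma \ref{blow}, $\xi\in\cK$. As $p$ is extreme, $\xi=p$ almost surely. Hence $u-p\cdot x=o(|x|)$, and the same holds for $u'$. Proposition \ref{unique} and $u(0)=u'(0)=0$ now give $u=u'$.

It follows that $u^{\gamma_n}-u^{\gamma'_n}\to0$ in probability for any two such sequences. Thus $u^\gamma$ converges in probability to a measurable function $p\cdot x+\chi_p$ of $H$. Stationarity of the gradient passes to the limit. Since $(H,p\cdot x+\chi_p)$ has the law of $(H,u)$, the function $\chi_p$ is a corrector.
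\end{proof}

\section{Periodic potentials with random defects}\label{defects}

If $V_{\rm per}$ and $V_0$ are Lipschitz continuous, the Hamiltonian \eqref{model} satisfies the assumptions of Corollary \ref{quadratic}, whatever the sign, size and density of the defects. To prove the corollary we use a standard estimate for Schr\"odinger semigroups, as in \cite{Si}.

\begin{proof}[Proof of Corollary {\rm\ref{quadratic}}]
Let $\mu_0=\min\Hh$. Lemma \ref{blow} gives $\mu_*\ge\Hh(0)\ge\mu_0$. Conversely, by Lemma \ref{stat}, almost surely there is a Lipschitz function $u$ with $\cN u\le\mu_0$. Testing this inequality with $\varphi^2$, where $\varphi\in C_c^\infty(\R^d)$, and completing the square, we obtain
$$
\int\Big(\frac12|\nabla\varphi|^2+V\varphi^2\Big)dx\ge-\mu_0\int\varphi^2dx .
$$
So the semigroup $S_s$ generated by $\frac12\triangle-V$ has norm at most $e^{\mu_0s}$ on $L^2$.

For $s\ge1$, we split $S_s1(x)$ into the contributions of $B_{Rs}(x)$ and of its complement. The first is at most $\|S_1\|_{L^2\to L^\infty}e^{\mu_0(s-1)}|B_{Rs}|^{1/2}$. By the Feynman--Kac formula, the second is at most $Ce^{s\|V\|_\infty-R^2s/(2d)}$. Choosing $R$ large, we get $S_s1\le C(1+s)^{d/2}e^{\mu_0s}$ for all $s\ge0$, with $C$ deterministic.

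For $\mu>\mu_0$, the function $h=\int_0^\infty e^{-\mu s}S_s1\,ds$ thus lies between two positive constants, and it solves $-\frac12\triangle h+(V+\mu)h=1$. By elliptic estimates $\nabla h$ is bounded by a constant. Since $\cN(-\log h)=\mu-1/h$, we have $\mu_*\le\mu$. Hence $\mu_*=\mu_0$.

Now let $d=2$. In view of Theorems \ref{main} and \ref{maincor}, only the statement on $\fh$ remains. If the subdifferential $\partial\fh(\xi)$ contains a minimum point of $\Hh$, this point also belongs to $\partial\fh(0)$, and $\fh$ is affine on $[0,\xi]$. Otherwise $\partial\fh(\xi)$ is a convex subset of $\{\Hh>\mu_*\}$ on which $\Hh$ is affine. By Theorem \ref{main} it is a single point.
\end{proof}

\section{Related settings}\label{related}

Theorem \ref{main} fails under the following natural changes of the assumptions.

Uniform convexity cannot be replaced by convexity, since $\Hh=H$ when $H$ does not depend on $x$.

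Finite range of dependence cannot be replaced by ergodicity. In the plane, take $V(x)=V_1(x_1)$, where $V_1$ is a sum of non-negative bumps with independent Bernoulli coefficients. Then $\Hh(p)=H_1(p_1)+\frac12p_2^2$, and the one-dimensional effective Hamiltonian $H_1$ is constant on an interval. So every level set contains a segment. By contrast, the proof of Proposition \ref{unique} applies to any stationary ergodic planar medium.

The viscosity cannot be removed. For first-order equations the same formula holds, with a flat piece in $H_1$, when $V_1$ is periodic and non-constant, and such a deterministic medium satisfies (H3).

Some questions are left open. For $d\ge3$ we do not exclude flat pieces of dimension between $1$ and $d-2$, because \eqref{corner} then fails in some transversal directions. We also do not treat the level $\mu_*$ itself, or the differentiability of $\Hh$.

\section{Appendix: properties of subsolutions}

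\begin{lemma}\label{app}
Let $A$ be open, $\mu\in\R$, $L>0$ and $\lambda=\lambda_L$.

{\rm(i)} The set $\cS_L^\mu(A)$ is convex. If $u_n\to u$ and $H_n\to H$ locally uniformly in $A$ and $A\times\R^d$, and $u_n\in\cS^\mu_L(A)$ for $H_n$, then $u\in\cS_L^\mu(A)$ for $H$.

{\rm(ii)} Let $A$ be bounded, $u\in\cS^\mu_L(A)\cap C(\overline A)$ and $U\in C^2(A)\cap C(\overline A)$, with $\cN U\ge\mu$. Then $u-U$ attains its maximum on $\partial A$.

{\rm(iii)} If $u_1,\dots,u_n\in\cS^\mu_L(A)$, then $u=-\lambda^{-1}\log\sum_je^{-\lambda u_j}$ belongs to $\cS^\mu_L(A)$, and $\min_ju_j-\lambda^{-1}\log n\le u\le\min_ju_j$.

{\rm(iv)} Let $u,u'\in\cS^\mu_L(A)\cap C^2(A)$, and let $\Phi\in C^2(\R)$ satisfy $|\Phi'|\le1/4$ and $|\Phi''|\le3\lambda/16$. Then $\frac12(u+u')+\Phi(u-u')\in\cS^\mu_L(A)$.
\end{lemma}

\begin{proof}
Claim (i) follows from the convexity of $H(x,\cdot)$ and the weak lower semicontinuity of convex integrals. By Jensen's inequality and (H1), the mollification $u_\e$ of $u\in\cS_L^\mu(A)$ at scale $\e$ satisfies $|\nabla u_\e|\le L$ and $\cN u_\e\le\mu+C\e$ at distance larger than $\e$ from $\partial A$.

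For (ii), let $\Lambda\ge1$ be a Lipschitz constant of $H(x,\cdot)$ on $\overline B_{L+1}$. If $\eta>0$ is small and $\e$ is small in terms of $\eta$, then $\cN(u_\e+\eta e^{4\Lambda x_1})<\mu$. Hence $u_\e+\eta e^{4\Lambda x_1}-U$ has no interior local maximum. We let $\e\to0$ and then $\eta\to0$.

For (iii), by mollification and (i) we may assume that the $u_j$ are smooth. Set $\theta_j=e^{-\lambda(u_j-u)}$, so that $\sum_j\theta_j=1$, and let $Q=\sum_j\theta_j|\nabla u_j-\nabla u|^2$. Then
$$
\nabla u=\sum_j\theta_j\nabla u_j,\qquad\triangle u=\sum_j\theta_j\triangle u_j-\lambda Q .
$$
By (H2), $H(x,\nabla u)\le\sum_j\theta_jH(x,\nabla u_j)-\frac\lambda2Q$. Therefore $\cN u\le\sum_j\theta_j\cN u_j$. The two bounds on $u$ are immediate.

For (iv), let $Z=u-u'$ and $\theta=\frac12+\Phi'(Z)\in[\frac14,\frac34]$. The function $v=\frac12(u+u')+\Phi(Z)$ has gradient $\theta\nabla u+(1-\theta)\nabla u'$. By (H2),
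$$
\cN v\le\theta\,\cN u+(1-\theta)\,\cN u'-\tfrac12\big(\lambda\theta(1-\theta)+\Phi''(Z)\big)|\nabla Z|^2\le\mu,
$$
because $\theta(1-\theta)\ge3/16$.
\end{proof}

\end{document}
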